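\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Ha}{\mathcal{H}}

\begin{document}

\title{On isoperimetric double bubbles in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of enclosing and separating two given volumes in the hyperbolic space $\Hy^n$ with the least area. We prove the double bubble conjecture: in every dimension and for all volumes, the only solution is the standard double bubble. Symmetrization reduces the problem to a planar network whose edges solve a linear first order ODE. The constants of integration are the differences of a potential defined on the faces of the network. Testing stability on a face where the potential is smallest, we show that all these constants vanish.
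\end{abstract}

\maketitle

\section{Introduction}

Let $\Hy^n$, $n\ge2$, be the hyperbolic space of curvature $-1$. A \emph{cluster} is a pair $E=(E_1,E_2)$ of disjoint Borel sets of finite perimeter and of positive finite volumes $|E_1|$, $|E_2|$. Its \emph{cells} are $E_1$, $E_2$ and the exterior $E_0=\Hy^n\setminus(E_1\cup E_2)$. Its area is
$$
P(E)=\tfrac12\bigl(P(E_0)+P(E_1)+P(E_2)\bigr),
$$
so that every interface is counted once. We set
$$
\mathcal I(v_1,v_2)=\inf\{P(E):\ |E_1|=v_1,\ |E_2|=v_2\}
$$
and call $E$ \emph{isoperimetric} if $P(E)=\mathcal I(|E_1|,|E_2|)$. Throughout, $\Ha^k$ is the $k$-dimensional Hausdorff measure and
$$
m=n-1 .
$$

By a \emph{cap} we mean a compact hypersurface which, in the Poincar\'e ball model, is a part of a Euclidean sphere or hyperplane bounded by a round $(n-2)$-sphere. A \emph{standard double bubble} is the cluster enclosed by three caps with a common boundary, along which they meet at $120^\circ$.

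\begin{conjecture}[see \cite{CF}, \cite{CHH}]\label{conj}
For all $v_1,v_2>0$ the isoperimetric clusters in $\Hy^n$ are exactly the standard double bubbles.
\end{conjecture}

In the other model spaces the corresponding problem has been solved.
\begin{itemize}
\item[1)] Euclidean space: by Foisy, Alfaro, Brock, Hodges and Zimba \cite{FABHZ} for $n=2$; by Hutchings, Morgan, Ritor\'e and Ros \cite{HMRR} for $n=3$, after the case of equal volumes \cite{HS}; and by Reichardt \cite{Rei} for all $n$. Another proof is due to Lawlor \cite{Law}.
\item[2)] Gaussian space: by Milman and Neeman \cite{MN1}.
\item[3)] The sphere: by Masters \cite{Mas} for $n=2$, and by Milman and Neeman \cite{MN2} for all $n$.
\end{itemize}
For clusters with more cells in $\R^n$ and $S^n$ see \cite{MN2} and the recent preprint \cite{Sul}.

Much less was known in hyperbolic space. Cotton and Freeman \cite{CF} proved Conjecture \ref{conj} in $\Hy^3$ for equal volumes. Corneli et al.\ \cite{CHH} extended this, with the help of a computer, to the case where the smaller volume is at least $85\%$ of the larger one. Both papers rely on Hutchings' bounds \cite{Hut} for the number of components of the cells. Milman and Xu \cite{MX} proved that standard bubbles are stable. We know of no other cases of the conjecture for $n\ge3$. The averaging argument which settles the spherical problem in \cite{MN2} depends on the sign of the curvature (see Remark \ref{trace}).

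In this paper we prove Conjecture \ref{conj} for all $n\ge2$ and all volumes (Theorem \ref{main}). The plane is included because the proof covers it; the point of the result is the case $n\ge 3$.

Our reduction to an ODE parallels the approach of Kolesnikov and Zhdanov \cite{KZ} to the isoperimetric problem for radially symmetric measures. They symmetrize the set, and observe that the equation of its generating curve becomes linear and of the first order for a suitable component $u$ of the normal. The problem is then to decide which values of the constant of integration $\lambda$ can occur, and in \cite{KZ} this is done numerically. For a double bubble the generating curve is replaced by a network. On each of its edges one gets
\begin{equation}\label{ode}
\frac{du}{d\rho}+\frac{m-1}{\rho}\,u=m\kappa,\qquad u=\kappa\rho+\lambda\rho^{1-m},
\end{equation}
where $\rho$ is the hyperbolic sine of the distance to the axis, $u$ is the normal derivative of $\rho$, and $\kappa$ is the mean curvature. There is now one unknown $\lambda$ for every edge, and the number of edges is unknown too. We show that all the $\lambda$'s vanish, without any bound on this number.

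Section 2 collects the known facts on existence, regularity and stability. In Section 3 we reduce the problem to rotationally symmetric clusters, by the argument of White and Hutchings \cite{Hut}. In Section 4 we derive (\ref{ode}). The constant $\lambda$ is the classical force of a Delaunay hypersurface (see \cite{KKMS}), and its balance at the vertices was used in \cite{HMRR}. We write the forces as differences of a potential $\Phi$ on the faces of the network, and prove that $\Phi\le0$ in the cell of highest pressure.

Section 5 contains the main new step. We take the odd test functions introduced by Milman and Neeman \cite{MN2}, but instead of averaging them over the cells we support one of them on the boundary of a single face, where $\Phi$ is minimal. This gives $\Phi\ge0$, and a convexity argument then gives $\Phi=0$. In Section 6 we exclude chains of several bubbles and complete the proof.

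\section{Existence, regularity and stability of isoperimetric clusters}

For an isoperimetric cluster we always replace $E_i$ by the open set of points having a neighborhood which lies in $E_i$ up to a null set. We put $\Sigma=\Hy^n\setminus(E_0\cup E_1\cup E_2)$. A point of $\Sigma$ is \emph{regular} if near it $\Sigma$ is a smooth hypersurface separating two different cells. It is \emph{triple} if near it $\Sigma$ consists of three $C^{1,\alpha}$ hypersurfaces which meet at $120^\circ$ along their common boundary and separate the three cells.

The following theorem is standard. For 1) and 3) see \cite{Alm}, \cite[Part IV]{Mag}, and, for manifolds, \cite[Chapter 13]{Mor}, \cite{CF}, \cite{Res}. For 2) see \cite{Tay}, \cite{Sim}, \cite{CES}, and the Riemannian formulation in \cite{MN2}.

\begin{theorem}\label{reg}
Isoperimetric clusters in $\Hy^n$ exist for all volumes. Each of them has the following properties.
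\begin{itemize}
\item[1)] $E_1$ and $E_2$ are bounded, $\Sigma$ is compact, and $\Ha^{n-1}(\Sigma)=P(E)$.
\item[2)] Outside a closed set of zero $\Ha^{n-2}$-measure, every point of $\Sigma$ is regular or triple.
\item[3)] At every $x\in\Sigma$ a sequence of blow-ups of $E$ converges to a partition of $\R^n$ into cones. The boundary of this partition is nonempty and is the closure of its regular part, which has zero mean curvature. If this boundary is a hyperplane, then $x$ is regular.
\end{itemize}
\end{theorem}

Let $\Sigma_{ij}$ be the set of regular points between $E_i$ and $E_j$, and let $\nu_{ij}$ be the unit normal pointing from $E_i$ to $E_j$. Let $A_{ij}=d\nu_{ij}$ be the second fundamental form and $\kappa_{ij}=\frac1m\operatorname{Tr}A_{ij}$ the mean curvature. At a triple point, for $\{i,j,k\}=\{0,1,2\}$, we put
\begin{equation}\label{conormal}
\eta_{ij}=\frac{\nu_{ik}+\nu_{jk}}{\sqrt3},\qquad
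q_{ij}=\frac{A_{ik}(\eta_{ik},\eta_{ik})+A_{jk}(\eta_{jk},\eta_{jk})}{\sqrt3}.
\end{equation}
The vector $\eta_{ij}$ is the outer conormal of $\Sigma_{ij}$. We denote by $\delta_X$ the first variation along a smooth compactly supported vector field $X$. For the next statement see \cite[Section 3]{HMRR} and, for manifolds, \cite{MN2}.

\begin{theorem}\label{var}
Let $E$ be an isoperimetric cluster.
\begin{itemize}
\item[1)] The map $X\mapsto(\delta_X|E_1|,\delta_X|E_2|)$ is onto $\R^2$. There are constants $p_0=0$, $p_1$, $p_2$, called pressures, such that $\kappa_{ij}=p_i-p_j$ and
$$
\delta_XP=m\,p_1\,\delta_X|E_1|+m\,p_2\,\delta_X|E_2| .
$$
\item[2)] Assume that all points of $\Sigma$ are regular or triple, and that the $\Sigma_{ij}$ are smooth up to the boundary. If $\delta_X|E_1|=\delta_X|E_2|=0$, then the functions $\varphi=\langle X,\nu_{ij}\rangle$ satisfy
$$
Q(\varphi):=\sum_{i<j}\Bigl(\int_{\Sigma_{ij}}\bigl(|\nabla\varphi|^2-(|A_{ij}|^2-m)\varphi^2\bigr)-\int_{\partial\Sigma_{ij}}q_{ij}\varphi^2\Bigr)\ge0 .
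$$
\end{itemize}
\end{theorem}

We do not know in advance that the exterior is connected, or that the pressures are nonnegative. As in \cite{FABHZ}, we get around this by allowing the volumes to increase. Fix $v_1,v_2>0$ for the rest of the paper.

\begin{definition}
A cluster is \emph{optimal} if it minimizes $P$ under the constraints $|E_1|\ge v_1$, $|E_2|\ge v_2$.
\end{definition}

An optimal cluster is isoperimetric for its own volumes.

\begin{lemma}\label{optimal}
Optimal clusters exist. Their pressures satisfy $p_i\ge0$, and $p_i=0$ if $|E_i|>v_i$.
\end{lemma}

\begin{proof}
Use the half-space model $\{(y,h):y\in\R^{m},\ h>0\}$. The unit field $-h\partial_h$ has divergence $m$, so $P(E)\ge P(E_1\cup E_2)\ge m(|E_1|+|E_2|)$. Hence, for existence, it is enough to show that $\mathcal I$ is lower semicontinuous on $(0,\infty)^2$.

For $0<\delta\le1$ the map $(y,h)\mapsto(\delta y,h)$ is $1$-Lipschitz and multiplies all volumes by $\delta^m$. Let $w^j\to w$ in $(0,\infty)^2$, and choose $\delta_j\to1$ with $\delta_j\le1$ and $\delta_j^mw^j_i\le w_i$ for $i=1,2$. Apply the map to an isoperimetric cluster with volumes $w^j$, and add the missing volumes as two distant small balls. This gives $\mathcal I(w)\le\mathcal I(w^j)+o(1)$.

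Let $E$ be optimal. By Theorem \ref{var} and the implicit function theorem, there is a smooth deformation which changes $|E_i|$ by $s$ and keeps the other volume fixed. It changes $P$ by $mp_is+o(s)$. Small $s>0$ are always allowed, and small $s<0$ are allowed if $|E_i|>v_i$.
\end{proof}

\section{Symmetrization}

We realize $\Hy^n$ as the hyperboloid $\{\langle x,x\rangle=-1,\ x_0>0\}$ in the Minkowski space with basis $\mathbf e_0,\dots,\mathbf e_n$, where $\langle x,x\rangle=-x_0^2+x_1^2+\dots+x_n^2$. Hyperplanes in $\Hy^n$ are totally geodesic. A hyperplane is a \emph{mirror} of $E$ if the reflection in it preserves every cell. It \emph{bisects} $E$ if it divides both $E_1$ and $E_2$ into parts of equal volume. Given a hyperplane $\Pi$, we denote by $E^+$ and $E^-$ the clusters obtained by keeping the part of $E$ on one side of $\Pi$ and reflecting it to the other side.

\begin{lemma}\label{bisect}
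Let $E$ be optimal.
\begin{itemize}
\item[1)] If $\Pi$ bisects $E$, then $E^+$ and $E^-$ are optimal and $\Ha^{n-1}(\Sigma\cap\Pi)=0$.
\item[2)] If $E$ has $j$ mutually orthogonal mirrors, $0\le j\le n-2$, then some hyperplane orthogonal to all of them bisects $E$. The corresponding clusters $E^\pm$ have $j+1$ mutually orthogonal mirrors.
\end{itemize}
\end{lemma}

\begin{proof}
The clusters $E^\pm$ have the same volumes as $E$, and
$$
P(E^+)+P(E^-)=2P(E)-2\Ha^{n-1}(\Sigma\cap\Pi).
$$
This proves 1). For 2), let the mirrors be $\{x_i=0\}$, $i>n-j$. Push the volume measures of $E_1$ and $E_2$ forward to $\R^{n-j}$ by $x\mapsto(x_1,\dots,x_{n-j})/x_0$. Since $n-j\ge2$, the ham sandwich theorem gives an affine hyperplane which bisects both measures. Its preimage is the required hyperplane.
\end{proof}

A cluster is \emph{rotationally symmetric} about a geodesic $\ell$ if every cell is invariant under the group $O(n-1)$ of isometries fixing $\ell$ pointwise. We choose coordinates so that
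$$
\ell=\Hy^n\cap V,\qquad V=\operatorname{span}(\mathbf e_0,\mathbf e_1),
$$
and write $x=(x_0,x_1,\rho\omega)$ with $\rho\ge0$ and $\omega=(\omega_2,\dots,\omega_n)\in S^{n-2}$.

\begin{proposition}\label{rot}
An optimal cluster with $n-1$ mutually orthogonal mirrors is rotationally symmetric about their intersection $\ell$.
\end{proposition}

\begin{proof}
For $n=2$ there is nothing to prove, so let $n\ge3$. The cells are invariant under $\omega\mapsto-\omega$. Hence every hyperplane containing $\ell$ bisects $E$.

Let $x\notin\ell$ be a regular point with normal $\nu$, and let $\xi$ be a unit vector tangent to the $O(n-1)$-orbit of $x$. The hyperplane $\Pi=\Hy^n\cap\xi^\perp$ contains $x$ and $\ell$. Suppose that $0<|\langle\nu,\xi\rangle|<1$. Then near $x$ the boundary of the optimal cluster $E^+$ consists of two sheets meeting at an angle different from $180^\circ$ along an $(n-2)$-dimensional manifold. This contradicts Theorem \ref{reg}. Thus $\langle\nu,\xi\rangle\in\{0,\pm1\}$.

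If $n\ge4$, the vectors $\xi$ form a connected sphere, and so $\langle\nu,\xi\rangle=0$. If $n=3$ and $\nu=\pm\xi$ at $x$, then by continuity the same holds near $x$. Then a piece of $\Sigma$ lies in a plane through $\ell$, contrary to Lemma \ref{bisect}. Hence the infinitesimal rotations about $\ell$ are tangent to $\Sigma$ almost everywhere. The indicators of the cells therefore have zero distributional derivative along them. Together with the mirrors, this gives invariance under $O(n-1)$.
\end{proof}

The space of orbits of $\Hy^n\setminus\ell$ is the hyperbolic half-plane
$$
D=\{(x_0,x_1,\rho):\ x_0=(1+x_1^2+\rho^2)^{1/2},\ \rho>0\},
$$
with boundary $\ell$. Let $\Gamma\subset D\cup\ell$ be the image of $\Sigma$. The components of $D\setminus\Gamma$ are called \emph{faces}. Each face belongs to one cell.

\begin{lemma}\label{graph}
Let $E$ be optimal and rotationally symmetric. Then all points of $\Sigma$ are regular or triple. The set $\Gamma$ is a finite union of edges, which are arcs or closed curves. Each end of an arc is either a vertex in $D$, where three edges meet at $120^\circ$, or a point of $\ell$, which lies on no other edge. The exterior $E_0$ has only one face.
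\end{lemma}

\begin{proof}
An orbit outside $\ell$ has positive $\Ha^{n-2}$-measure. By Theorem \ref{reg}, all points of $\Sigma\setminus\ell$ are therefore regular or triple.

Let $x\in\Sigma\cap\ell$ and $n\ge3$. The blow-up at $x$ is $O(n-1)$-invariant, so its regular part off the axis is made of circular cones about the axis. The only such cone with zero mean curvature is the hyperplane orthogonal to the axis. Hence $x$ is regular and $\Sigma$ is orthogonal to $\ell$ at $x$. If $n=2$, then $x$ is regular or triple. A reflection cannot preserve each of three sectors, so $x$ is regular. Since the reflection preserves both sides of $\Sigma$, the curve is orthogonal to $\ell$. The description of $\Gamma$ now follows by compactness.

There is only one unbounded face. If $E_0$ had a bounded face, we could add the corresponding region to an adjacent cell. This would increase one volume and decrease the area, which is impossible.
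\end{proof}

\section{Stationary rotationally symmetric clusters}

In this section and the next, $E$ is an optimal rotationally symmetric cluster. We number the cells so that
$$
p_1\ge p_2\ge p_0=0,
$$
and write $p(f)$ for the pressure of the cell containing a face $f$. Consider an edge between faces $f$ and $g$, with unit normal $\nu$ pointing from $f$ to $g$. It generates a hypersurface of mean curvature $\kappa=p(f)-p(g)$. Put
$$
u=\partial_\nu\rho .
$$
This is the $\rho$-component of the vector $\nu$. We parametrize the edge by arc length $s$ and denote its geodesic curvature by $k$, so that
\begin{equation}\label{frenet}
\dot\nu=k\dot x,\qquad \ddot x=x-k\nu .
\end{equation}

\begin{lemma}\label{integral}
On every edge there is a constant $\lambda$ such that
\begin{equation}\label{u}
u=\kappa\rho+\lambda\rho^{1-m}.
\end{equation}
Moreover,
\begin{equation}\label{curv}
u-k\rho=m\lambda\rho^{1-m},\qquad |A|^2=m\kappa^2+m(m-1)\lambda^2\rho^{-2m}.
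\end{equation}
The edges are smooth up to their ends, and $\lambda=0$ on every edge which reaches $\ell$.
\end{lemma}

\begin{proof}
The principal curvatures are $k$ and, with multiplicity $m-1$, $u/\rho$. Hence
$$
k+(m-1)u/\rho=m\kappa .
$$
This is a nonsingular equation for a curve in $D$, so the edges are smooth up to the vertices. By (\ref{frenet}), $\dot u=k\dot\rho$, and therefore
$$
\frac{d}{ds}\bigl(\rho^{m-1}u-\kappa\rho^m\bigr)=\rho^{m-1}\dot\rho\,\bigl(k+(m-1)u/\rho-m\kappa\bigr)=0 .
$$
This is (\ref{u}). It gives $u/\rho=\kappa+\lambda\rho^{-m}$ and $k=\kappa-(m-1)\lambda\rho^{-m}$, and (\ref{curv}) follows. At a point of $\ell$ the hypersurface is smooth and orthogonal to $\ell$. Thus $u=\rho=0$ there, and $\lambda=0$.
\end{proof}

Note that $u$, $k$, $\kappa$ and $\lambda$ all change sign with $\nu$.

\begin{example}\label{umbilic}
Let $\lambda=0$. Then $A=\kappa\,\mathrm{Id}$, so the edge generates a piece of a sphere or hyperplane of the Poincar\'e model. The vector
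$$
c=\nu-\kappa x
$$
is constant along this piece. It is nonzero, and it lies in $V$ by (\ref{u}). Since $\langle x,c\rangle=\kappa$, the edge is a straight segment in the coordinates $(x_0,x_1)$ on $D$.
\end{example}

\begin{lemma}\label{potential}
There is a function $\Phi$ on the set of faces such that
\begin{equation}\label{diff}
\lambda=\Phi(f)-\Phi(g)
\end{equation}
on every edge with normal pointing from $f$ to $g$, and $\Phi(f)=0$ whenever $\overline f$ meets $\ell$. In particular, $\Phi=0$ on the exterior face.
\end{lemma}

\begin{proof}
Orient the three normals at a vertex cyclically. Then they add up to zero, and so do the three mean curvatures. By (\ref{u}) the three constants $\lambda$ add up to zero. Since $D$ is simply connected, (\ref{diff}) defines $\Phi$ up to an additive constant. The edges which reach $\ell$ have $\lambda=0$, so $\Phi$ is constant near $\ell$. We take this constant to be $0$.
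\end{proof}

Write $(x_0,x_1)=\sqrt{1+\rho^2}\,(\cosh t,\sinh t)$. The curves $\{t=\mathrm{const}\}$ in $D$ are the geodesic rays orthogonal to $\ell$. We traverse them away from $\ell$, that is, in the direction of $\nabla\rho$. Call such a ray \emph{generic} if its closure contains no end of an edge and it is transversal to all edges. By Sard's theorem, the ray is generic for almost every $t$. A generic ray crosses $\Gamma$ finitely many times. At a crossing from $f$ into $g$ we have $u>0$, that is,
\begin{equation}\label{cross}
\bigl(p(f)-p(g)\bigr)\rho^m+\Phi(f)-\Phi(g)>0 .
\end{equation}

\begin{lemma}\label{ray}
If $p(f)=p_1$, then $\Phi(f)\le0$. The inequality is strict if some generic ray enters $f$ through an edge.
\end{lemma}

\begin{proof}
Take a generic ray which meets $f$. Let it pass through the faces $f_0,\dots,f_N=f$, and let the crossings occur at $\rho_1<\dots<\rho_N$. Put $\rho_0=0$. By Lemma \ref{potential}, $\Phi(f_0)=0$. This settles the case $N=0$. If $N\ge1$, we add the inequalities (\ref{cross}) and sum by parts:
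$$
\Phi(f)<\sum_{j=1}^N\bigl(p(f_{j-1})-p(f_j)\bigr)\rho_j^m
=\sum_{j=1}^N\bigl(p(f_{j-1})-p_1\bigr)\bigl(\rho_j^m-\rho_{j-1}^m\bigr)\le0 . \qedhere
$$
\end{proof}

We end the section with a description of the standard double bubbles. The next lemma is known (see \cite{CF}). We include a proof, which also gives their volumes and areas.

\begin{lemma}\label{standard}
Two standard double bubbles with the same volumes are congruent. The two outer caps of a standard double bubble have nonzero mean curvature.
\end{lemma}

\begin{proof}
In the Poincar\'e ball $\{y=(y_1,y'):|y|<1\}$ we may assume that the common boundary of the caps is $\{y_1=0,\ |y'|=a\}$, where $0<a<1$. Introduce toroidal coordinates
$$
y_1=\frac{a\sin\beta}{\cosh\tau+\cos\beta},\qquad
y'=\frac{a\,\omega\sinh\tau}{\cosh\tau+\cos\beta},\qquad \tau\ge0,\ |\beta|<\pi .
$$
The hyperbolic metric becomes $w^2(d\tau^2+d\beta^2+\sinh^2\tau\,d\omega^2)$, where
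$$
w=\frac{2a}{\cosh\tau+\cos\beta-a^2(\cosh\tau-\cos\beta)} .
$$
The caps with the given boundary are the level sets of $\beta$ with $a\tan(|\beta|/2)<1$, and $\beta$ is the angle which the cap makes with the flat disc. Its area is $\Ha^{n-2}(S^{n-2})\int_0^\infty w^{n-1}\sinh^{n-2}\tau\,d\tau$. Only the cap $\beta=0$ has zero mean curvature.

A standard double bubble consists of the caps $\beta-\frac{2\pi}3$, $\beta$, $\beta+\frac{2\pi}3$, where $|\beta|<\frac\pi3$. This proves the second assertion. After a reflection, if necessary, the volumes are
$$
|E_1|=\int_{\beta-2\pi/3}^{\beta}G(a,\gamma)\,d\gamma,\qquad
|E_2|=\int_{\beta}^{\beta+2\pi/3}G(a,\gamma)\,d\gamma,
$$
where $G(a,\beta)=\Ha^{n-2}(S^{n-2})\int_0^\infty w^n\sinh^{n-2}\tau\,d\tau$. The function $G$ is even in $\beta$, and strictly increasing in $a$ and in $|\beta|$. Hence both volumes strictly increase with $a$. As $\beta$ increases, $|E_2|$ strictly increases and $|E_1|$ strictly decreases.

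Let $(a,\beta)\ne(a',\beta')$ be the parameters of two standard double bubbles, with $a\le a'$. We can pass from the first to the second through $(a,\beta')$ without leaving the range of admissible parameters. Then $|E_2|$ strictly increases if $\beta\le\beta'$, and $|E_1|$ strictly increases if $\beta\ge\beta'$.
\end{proof}

\section{Computation of the constants of integration}

We now use stability. When we speak of the edges $e$ of a given face, their normals point out of that face.

\begin{proposition}\label{test}
Let $f$ be a face whose closure is a compact subset of $D$. Then
\begin{equation}\label{S}
S(f):=\sum_{e\subset\partial f}\lambda_e\Bigl(\int_e\bigl(\kappa_e\rho-(m-1)\lambda_e\rho^{1-m}\bigr)\,ds+\frac1{\sqrt3}\sum_{x\in\partial e}\rho(x)\Bigr)\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi=\rho$ on the edges of $f$, and $\psi=0$ on the other edges. Put $\varphi=\psi\,\omega_2$. Thus $\varphi=x_2$ on the hypersurfaces generated by $\partial f$.

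We first check that $Q(\varphi)\ge0$. At a vertex of $f$, take the vector of length $2\rho/\sqrt3$ directed along the edge which does not bound $f$. Its normal components on the three edges are the three values of $\psi$. So there is a smooth field $Y_0$, compactly supported in $D$, such that $\psi-\langle Y_0,\nu\rangle$ vanishes at all vertices and near $\ell$. On every edge this difference is an $H^1$-limit of smooth functions supported in the interior of the edge, in a fixed compact subset of $D$. Therefore $\psi$ is an $H^1$-limit of normal components of smooth fields $Y$ supported in a fixed compact subset of $D$. Lift $Y$ to an $O(n-1)$-invariant field on $\Hy^n$, and put $X=\omega_2Y$. Since $\omega_2$ has zero mean on $S^{n-2}$, we have $\delta_X|E_1|=\delta_X|E_2|=0$. Theorem \ref{var} gives, in the limit, $Q(\varphi)\ge0$.

We compute $Q(\varphi)$ by integrating by parts. The area element is $\rho^{m-1}ds\,d\omega$. On a hypersurface of $\Hy^n$ one has $\Delta x=mx-m\kappa\nu$, so $\Delta x_2=mx_2-m\kappa u\,\omega_2$. By (\ref{u}) and (\ref{curv}), on an edge of $f$,
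\begin{align*}
-\varphi\bigl(\Delta\varphi+(|A|^2-m)\varphi\bigr)\rho^{m-1}
&=\omega_2^2\bigl(m\kappa\rho u-|A|^2\rho^2\bigr)\rho^{m-1}\\
&=m\,\omega_2^2\,\lambda\bigl(\kappa\rho-(m-1)\lambda\rho^{1-m}\bigr).
\end{align*}

Now consider a vertex where $f$ meets the faces $g$ and $h$. We label the edges by ordered pairs of faces, the normal pointing from the first face to the second. By (\ref{conormal}) and (\ref{curv}), the boundary term of the edge between $f$ and $g$ is
\begin{align*}
\varphi\,(\partial_\eta\varphi-q\varphi)\,\rho^{m-1}
&=\frac{\omega_2^2\,\rho^m}{\sqrt3}\bigl((u-k\rho)_{fh}+(u-k\rho)_{gh}\bigr)\\
&=\frac{m\,\omega_2^2\,\rho}{\sqrt3}\,(\lambda_{fh}+\lambda_{gh}).
\end{align*}
The edge between $f$ and $h$ gives the same expression with $g$ and $h$ interchanged, and the third edge gives nothing. Since $\lambda_{gh}+\lambda_{hg}=0$, the vertex contributes $m\,\omega_2^2\,\rho\,(\lambda_{fg}+\lambda_{fh})/\sqrt3$. Altogether,
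$$
Q(\varphi)=m\,S(f)\int_{S^{n-2}}\omega_2^2\,d\omega . \qedhere
$$
\end{proof}

We shall use two more identities. By (\ref{u}),
\begin{equation}\label{other}
\lambda\bigl(\kappa\rho-(m-1)\lambda\rho^{1-m}\bigr)=\lambda u-m\lambda^2\rho^{1-m}.
\end{equation}
Since $\Delta\rho=2\rho$ in the hyperbolic plane, for $f$ as in Proposition \ref{test} the divergence theorem gives
\begin{equation}\label{flux}
\int_{\partial f}u\,ds=2\int_f\rho\,d\Ha^2>0 .
\end{equation}

\begin{remark}\label{trace}
If one adds the expressions $S(f)$ over all faces, the vertex terms cancel and the result is
$$
4\sum_{f:\,\Phi(f)\ne0}\Phi(f)\int_f\rho\,d\Ha^2-2m\sum_e\lambda_e^2\int_e\rho^{1-m}ds .
$$
In Euclidean space $\rho$ is harmonic in the half-plane and the first sum is absent. This is the rotationally symmetric case of the averaging argument of \cite{MN2}. In $\Hy^n$ the first sum is linear in the unknown constants and has no evident sign. For this reason we work with a single face.
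\end{remark}

\begin{proposition}\label{positive}
$\Phi\ge0$ on all faces.
\end{proposition}

\begin{proof}
Suppose that the minimum of $\Phi$ is negative, and let it be attained at $f$. By Lemma \ref{potential}, $f$ is not the exterior face and $\overline f$ is a compact subset of $D$. By (\ref{diff}), $\lambda_e\le0$ on all edges of $f$. In particular the vertex terms in (\ref{S}) are nonpositive.

\emph{Case 1: $f$ belongs to $E_2$.} Let $e$ be an edge between $f$ and $g$. If $g$ is the exterior face, then $\lambda_e=\Phi(f)$. If $g$ belongs to $E_1$, then $\Phi(g)\le0$ by Lemma \ref{ray}. In this case also $\kappa_e\le0$, so $u\le0$ on $e$ by (\ref{u}). In both cases
$$
\lambda_eu=\Phi(f)\,u-\Phi(g)\,u\le\Phi(f)\,u\quad\text{on }e .
$$
By (\ref{other}) and (\ref{flux}),
$$
S(f)\le\sum_{e\subset\partial f}\int_e\lambda_eu\,ds\le\Phi(f)\int_{\partial f}u\,ds<0 .
$$
This contradicts Proposition \ref{test}.

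\emph{Case 2: the minimum is attained only on faces of $E_1$.} The neighbors of $f$ belong to other cells, so $\lambda_e<0$ and $\kappa_e\ge0$ on all edges of $f$. The factor multiplying $\lambda_e$ in (\ref{S}) is then nonnegative. It could vanish only if $e$ were closed, $\kappa_e=0$ and $m=1$, that is, if $e$ were a closed geodesic of $\Hy^2$. So it is positive, and again $S(f)<0$.
\end{proof}

\begin{theorem}\label{zero}
The closure of every face meets $\ell$. Consequently, $\lambda=0$ on all edges, and $\Gamma$ contains no cycles.
\end{theorem}

\begin{proof}
By Lemma \ref{ray} and Proposition \ref{positive}, $\Phi=0$ on the faces of $E_1$, and a generic ray never enters a face of pressure $p_1$ through an edge. Hence the closure of every face of $E_1$ meets $\ell$. Also $p_1>0$, because some generic rays do enter the exterior through an edge. Finally, a generic ray cannot pass from $E_0$ to a face $g$ of $E_2$, since (\ref{cross}) would read $-p_2\rho^m-\Phi(g)>0$. Thus the only possible crossings are
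$$
E_1\to E_2,\qquad E_2\to E_0,\qquad E_1\to E_0 .
$$
In particular:
\begin{itemize}
\item[$(*)$] a generic ray which crosses an edge between $E_1$ and $E_0$ has no other crossing, and does not meet $E_2$.
\end{itemize}

Suppose that $f$ is a face of $E_2$ with $\overline f\subset D$. We claim that $f$ has at most two vertices. The set $J=t(f)$ is an open interval. Let $x$ be a vertex of $f$, and let $e_x$ be the edge between $E_1$ and $E_0$ which starts at $x$. On this edge $\lambda=0$ and $u=p_1\rho>0$. So $e_x$ is transversal to the rays, and $t$ is strictly monotone along it. The interval $t(e_x)$ has an endpoint $t(x)\in\overline J$, and by $(*)$ it does not overlap $J$. Hence $t(x)$ is an endpoint of $J$, and $t(e_x)$ lies on the side opposite to $J$. If two vertices $x\ne x'$ gave the same endpoint, some generic ray would cross both $e_x$ and $e_{x'}$, contrary to $(*)$. This proves the claim.

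Recall that $(x_0,x_1)$ are coordinates on $D$. By the claim, there is a nonconstant affine function of these coordinates,
$$
h(x)=\langle x,\theta\rangle+\gamma,\qquad \theta\in V\setminus\{0\},
$$
which vanishes at all vertices of $f$. Changing its sign if necessary, we may assume that its maximum over $\overline f$ is positive. Since $h$ has no critical points in $D$, the maximum is attained at an interior point $x$ of an edge $e$ of $f$. All neighbors of $f$ have $\Phi=0$, so $\lambda_e=\Phi(f)\ge0$.

If $\lambda_e=0$, then $e$ is a straight segment by Example \ref{umbilic}. Its ends are vertices of $f$, so $h=0$ on $e$. This is a contradiction.

Let $\lambda_e>0$. At the point $x$ we have $\langle\dot x,\theta\rangle=0$ and $\langle\nu,\theta\rangle>0$. Therefore $\theta=-\langle x,\theta\rangle x+\langle\nu,\theta\rangle\nu$. The $\rho$-component of $\theta$ is zero, which gives $\langle x,\theta\rangle\rho=\langle\nu,\theta\rangle u$. By (\ref{frenet}) and (\ref{curv}),
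$$
\frac{d^2h}{ds^2}=\langle x,\theta\rangle-k\langle\nu,\theta\rangle
=\langle\nu,\theta\rangle\,\frac{u-k\rho}{\rho}=m\lambda_e\rho^{-m}\langle\nu,\theta\rangle>0 .
$$
This is impossible at a maximum.

We have shown that the closure of every face meets $\ell$. By Lemma \ref{potential}, $\Phi=0$ and $\lambda=0$. A cycle of $\Gamma$ would lie in $D$, and would enclose a face whose closure misses $\ell$.
\end{proof}

\section{The double bubble theorem}

The aim of this section is to prove Conjecture \ref{conj}.

\begin{theorem}\label{main}
Let $n\ge2$ and $v_1,v_2>0$. Up to isometry, there is exactly one standard double bubble $B$ in $\Hy^n$ with volumes $v_1,v_2$. Every cluster $E$ with these volumes satisfies
$$
P(E)\ge P(B).
$$
Equality holds if and only if $E$ is congruent to $B$ up to null sets.
\end{theorem}

It remains to exclude the networks which are disconnected or have several vertices. We do this by sliding and rolling parts of the cluster, an idea taken from \cite{FABHZ} and \cite{Hut}.

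\begin{lemma}\label{connected}
If $E$ is optimal and rotationally symmetric, then $\Gamma$ is a tree.
\end{lemma}

\begin{proof}
By Theorem \ref{zero} every component of $\Gamma$ is a tree, and its leaves lie on $\ell$. Suppose that $\Gamma$ is disconnected. Let $\Sigma'$ be the part of $\Sigma$ generated by one component, and let $\Sigma''=\Sigma\setminus\Sigma'$. Both sets meet $\ell$. So we can translate $\Sigma'$ along $\ell$ until, at a first time $s_0$, the translate $\Sigma'(s_0)$ touches $\Sigma''$.

For $s<s_0$ this motion extends to a compactly supported $O(n-1)$-equivariant isotopy which fixes $\Sigma''$. The area of the cluster does not change. Neither do the volumes, because $\Sigma'\cap\partial E_i$ is a closed oriented piecewise smooth hypersurface, and the flux of a Killing field through it is zero. As $s\to s_0$ we obtain a rotationally symmetric cluster with the same volumes, which is optimal by the lower semicontinuity of $P$.

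Its boundary is contained in $\Sigma'(s_0)\cup\Sigma''$ and has area $\Ha^{n-1}(\Sigma')+\Ha^{n-1}(\Sigma'')$. Hence these two sets overlap in a null set, and the boundary has full measure in their union. At a point of contact its density is thus at least $2$. But by Lemma \ref{graph} all its points have density $1$ or $3/2$.
\end{proof}

\begin{proposition}\label{symmetric}
Every optimal rotationally symmetric cluster is a standard double bubble.
\end{proposition}

\begin{proof}
There are at least three faces, so the tree $\Gamma$ has a vertex. If it has only one, then $\Gamma$ consists of three edges joining this vertex to $\ell$. By Example \ref{umbilic} they generate three caps, and we are done.

Otherwise some edge $e$ joins two vertices $a$ and $b$. Let $c\in V$ be the vector which Example \ref{umbilic} associates with $e$. Let $c_a$ and $c_b$ be the vectors associated with another edge at $a$ and another edge at $b$. The projections of $c$ and $c_a$ onto $T_a\Hy^n$ are two nonparallel normals. So $\{c,c_a\}$ is a basis of $V$, and likewise $\{c,c_b\}$. Choose $\theta\in V\setminus\{0\}$ with $\langle\theta,c\rangle=0$. Then $\langle\theta,c_a\rangle\ne0$. The linear map
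$$
Kx=\langle x,\theta\rangle\,\mathbf e_2-x_2\,\theta
$$
defines a Killing field on $\Hy^n$. It is tangent to the hypersurface generated by $e$, since there $\langle Kx,\nu\rangle=\langle Kx,c\rangle=0$.

Remove a small open arc from the middle of $e$. The tree splits into two compact parts $\Gamma_a\ni a$ and $\Gamma_b\ni b$. Take a smooth compactly supported $O(n-1)$-invariant function $\chi$, equal to $1$ near $\Gamma_a$ and to $0$ near $\Gamma_b$. Let $E(s)$ be the image of $E$ under the flow of $\chi K$, and let $\Sigma(s)$ be its boundary. Since $K$ is a Killing field,
$$
\frac{d}{ds}|E_i(s)|=\int_{E_i(s)}\langle\nabla\chi,K\rangle,\qquad
\frac{d}{ds}P(E(s))=\int_{\Sigma(s)}\langle\nabla^{\Sigma(s)}\chi,K\rangle .
$$
In a neighborhood of $\operatorname{supp}\nabla\chi$ the field $\chi K$ is tangent to $\Sigma$. Hence, for small $s$, the clusters $E(s)$ and $E$ coincide near $\operatorname{supp}\nabla\chi$, and the integrals do not depend on $s$. They vanish at $s=0$, because the integrands are odd in $x_2$. Thus $E(s)$ is optimal for small $s$.

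The cluster $E(s)$ has the $n-2$ mirrors $\{x_i=0\}$, $i\ge3$. By Lemma \ref{bisect} it is bisected by a hyperplane $\Pi$ orthogonal to them, and $\Ha^{n-1}(\Sigma(s)\cap\Pi)=0$. By Proposition \ref{rot} the optimal clusters $E(s)^+$ and $E(s)^-$ are rotationally symmetric about the same geodesic $\Hy^n\cap V'$, where $\dim V'=2$. Apply Theorem \ref{zero} and Example \ref{umbilic} to both of them. We find that $\nu-\kappa x\in V'$ at almost every point of $\Sigma(s)$.

Near $b$ nothing has moved, so $c,c_b\in V'$ and $V'=V$. Near $a$ the cluster has been moved by the isometry $\exp(sK)$. So $V$ contains the vector
$$
\exp(sK)\,c_a=c_a+s\langle c_a,\theta\rangle\,\mathbf e_2+O(s^2).
$$
This is false for small $s\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show, by descending induction on $j$, that every optimal cluster $E$ with $j$ mutually orthogonal mirrors is standard. For $j=n-1$ this follows from Propositions \ref{rot} and \ref{symmetric}.

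Let $j\le n-2$, and take $\Pi$ as in Lemma \ref{bisect}. By the induction hypothesis $E^+$ and $E^-$ are standard, and by Lemma \ref{standard} they are congruent. Call \emph{poles} the three points where the caps of a standard double bubble meet its axis. The pole of a cap is its only point equidistant from all points of its boundary. The reflection in $\Pi$ preserves each cap of $E^\pm$, so it fixes the poles. Thus $\Pi$ contains the axes of $E^+$ and $E^-$.

Since $\Ha^{n-1}(\Sigma\cap\Pi)=0$, the clusters $E^+$ and $E^-$ have the same section by $\Pi$. This section is a standard double bubble in $\Pi$ (a pair of adjacent intervals if $n=2$), and it determines the poles. An isometry taking $E^+$ to $E^-$ therefore fixes the poles, and hence the whole axis. So $E^+=E^-=E$, and the induction is complete.

For $j=0$ we get that every optimal cluster is standard. Its pressures are nonzero by Lemma \ref{standard}, so by Lemma \ref{optimal} its volumes are exactly $v_1$ and $v_2$. Since optimal clusters exist, there is a standard double bubble $B$ with these volumes, and $P(B)=\mathcal I(v_1,v_2)$. Any cluster with the same volumes and the same area is optimal too. Hence it is standard, and by Lemma \ref{standard} it is congruent to $B$.
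\end{proof}

\begin{remark}
For three or more enclosed volumes the space of orbits given by symmetrization has dimension at least three, and the first integral (\ref{u}) is not available. Our argument does not apply to that case.
\end{remark}

\end{document}
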